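# A moment of Weyl strength for individual Dirichlet *L*-functions and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\chi$ be a primitive Dirichlet character of squarefree conductor $q$. We prove that the twenty-fourth moment of $L(1/2+it,\chi)$ over $|t|\leqslant T$ is $O((qT)^{4+\epsilon})$, with no relation between $q$ and $T$. Thus the hybrid Weyl bound of Petrow–Young can be nearly attained on only a few unit intervals. We also obtain a uniform bound for the twelfth moment, and a twisted form of Jutila's twelfth moment of central values for Maaß forms. The proof rests on a Motohashi-type inequality for an amplified cubic moment over an arbitrary collection of spectral windows.

## Contents

1. Introduction
2. Arithmetic and automorphic tools
3. Proof of Theorem 1.1
4. Implications

A. Large heights

## 1. Introduction

A high moment records how often an *L*-function can be nearly as large as the best pointwise bound allows. For a primitive character $\chi$ modulo $q$, we study

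$$\mathcal I_k(T;\chi)=\int_{-T}^{T}\Big|L\Big(\frac12+it,\chi\Big)\Big|^k\,dt .$$

We say that an estimate has *Weyl strength* if it reads $\mathcal I_k\ll(qT)^{k/6+\epsilon}$. Such an estimate contains the Weyl bound $L(1/2+it,\chi)\ll(qT)^{1/6+\epsilon}$, and it says that the whole integral costs no more than one point. This article proves such an estimate for all squarefree $q$ and all $T$.

### 1.1. Overview and motivation

The model is Heath-Brown's twelfth moment of the Riemann zeta function [7], reproved by Iwaniec [10] and recently sharpened by de Faveri–Pandey [2]. Kaneko [13] obtained its analogue for a character of prime conductor from a version of Motohashi's formula. His result requires $q\ll T^{1/2-\epsilon}$, and he points out that his family is too small to give subconvexity in $q$ at bounded height.

When $q$ is large, the Weyl bound comes instead from the cubic moment of Conrey–Iwaniec [1], Young [28] and Petrow–Young [22, 23]. That method bounds each unit interval separately, so it loses a factor $T$ in $\mathcal I_k$. The following table omits factors $(qT)^\epsilon$.

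| Range | Bound | Source |
|---|---|---|
| $q=1$ | $\mathcal I_{12}\ll T^{2}$, now $T^{2-\delta}$ | [7], [2] |
| $q$ prime, $T\geqslant q^{2+\epsilon}$ | $\mathcal I_{12}\ll (qT)^2$ | Kaneko [13] |
| all $q,T$ | $\mathcal I_{12}\ll q^3T^2$ | Meurman [15] |
| all $q,T$ | $\mathcal I_{12}\ll q^2T^3$, $\ \mathcal I_{24}\ll q^4T^5$ | Petrow–Young [22, 23] |
| $q$ squarefree, all $T$ | $\mathcal I_{24}\ll (qT)^4$ | Theorem 1.1 |

Twelfth moments over the characters of a smooth or prime power modulus have been treated by Nunes [21], Milićević–White [17] and Miao–Zhang [16]. These works depend on factoring the modulus.

### 1.2. Statement of main result

Let $N(T,V)$ be the largest cardinality of a $1$-spaced subset of $[T,2T]$ on which $|L(1/2+it,\chi)|\geqslant V$.

**Theorem 1.1.** *Let $\chi$ be a primitive character of squarefree conductor $q$. For all $T\geqslant2$ and $V>0$, we have*

$$N(T,V)\ll_\epsilon (qT)^{4+\epsilon}V^{-24}\tag{1.1}$$

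*and*

$$\int_{-T}^{T}\Big|L\Big(\frac12+it,\chi\Big)\Big|^{24}dt\ll_\epsilon(qT)^{4+\epsilon}.\tag{1.2}$$

The exponent $4$ in equation (1.2) cannot be lowered without improving the Weyl bound for prime conductors.

### 1.3. Quantitative applications

Throughout, $\chi$ is as in Theorem 1.1.

**Corollary 1.2.** *For $\delta>0$, we have $|L(1/2+it,\chi)|\leqslant(qT)^{1/6-\delta}$ for all $|t|\leqslant T$ outside $O_\epsilon((qT)^{24\delta+\epsilon})$ unit intervals.*

Kaneko's bound survives, with a small loss, when the restriction on $q$ is removed.

**Corollary 1.3.** *For all $T\geqslant2$, we have $\mathcal I_{12}(T;\chi)\ll_\epsilon(qT)^{2+1/17+\epsilon}$.*

Jutila [12] proved that $\sum_{t_j\leqslant T}L(1/2,u_j)^{12}\ll T^{4+\epsilon}$ for the Hecke–Maaß forms $u_j$ of level one; see Humphries–Khan [8] for the weight aspect. Our method gives a version with a large twist.

**Theorem 1.4.** *Let $2\leqslant T\leqslant q^{1/2}$. Let $f$ run over the non-dihedral Hecke–Maaß newforms of level dividing $q$ and central character $\overline\chi^2$. Then*

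$$\sum_{|t_f|\leqslant T}L\Big(\frac12,f\otimes\chi\Big)^{12}\ll_\epsilon(qT)^{4+\epsilon}.$$

*In particular, $\sum_{t_j\leqslant T}L(1/2,u_j\otimes\chi)^{12}\ll_\epsilon(qT)^{4+\epsilon}$ if $\chi$ is quadratic.*

The bound furnished by [22, 28] is $q^{4+\epsilon}T^{5+\epsilon}$.

**Remark 1.5.** We do not reach Weyl strength for the twelfth moment in general. Nor do we prove the conjecture $\sum_\chi\mathcal I_{12}(T;\chi)\ll(qT)^{2+\epsilon}$ singled out in [13], or any improvement of the pointwise Weyl bound.

### 1.4. Sketch of the method

Suppose that $|L(1/2+it,\chi)|\approx V$ in $R$ unit windows of height $T\leqslant q^{1/2}$. Each window carries a family of about $qT$ automorphic forms with nonnegative central values. Its Eisenstein series contribute $V^6$ to the cubic moment.

We give each window its own amplifier of length $\Lambda$, in the manner of Duke–Friedlander–Iwaniec [3], and then add the windows. The main term becomes $RqT/\Lambda$. The dual term is a fourth moment of Dirichlet *L*-functions, integrated over $|t|\leqslant T$ against an oscillating weight.

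The weights of different windows are nearly orthogonal. This helps only if the fourth moment does not concentrate at a few heights. We show that it does not, because the average over characters alone has Lindelöf size at *each* height up to $q^{1/2}$. The outcome is

$$RV^6\lessapprox \frac{RqT}{\Lambda}+\Lambda qT\sqrt R,$$

and $\Lambda=R^{1/4}$ gives equation (1.1).

Orthogonality between windows is the idea behind [7, 10]. Identities for cubic moments go back to Motohashi [19]; see Nelson [20], Wu [26] and, for Hecke twists, Kwan [14]. Like Ivić [9] and Frolenkov [5], we transform only two of the three factors. This leads to a sum over $2\times2$ matrices, as in [26].

### 1.5. Organisation of the article

Section 2 collects tools and proves the fourth moment bound at a fixed height. Section 3 proves Theorem 1.1, and Section 4 treats the applications. Appendix A handles heights above $q^{1/2}$, where Heath-Brown's method suffices.

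### 1.6. Basic notation and conventions

We put $C=qT$ and $e(x)=e^{2\pi ix}$. We may assume that $C$ is large and, by [7], that $q>1$. The letter $\eta$ is a small fixed positive number. The letter $\epsilon$ is arbitrarily small, also in terms of $\eta$, and may change between occurrences.

We write $A\preccurlyeq B$ for $A\ll C^\epsilon B$, and *negligible* means smaller than any power of $C^{-1}$. A smooth function $W$ is *inert* if it is supported in a fixed compact subset of $(0,\infty)$ and $W^{(j)}\ll_jC^{j\epsilon}$.

We write $\tau(n)$ for the divisor function and $r_q(n)$ for the Ramanujan sum. Dirichlet characters vanish at non-integers.

## 2. Arithmetic and automorphic tools

### 2.1. A character sum on matrices

For an integer matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, let

$$\mathcal H(\gamma)=\sum_{\substack{u,v\ (\mathrm{mod}\ q)\\ b+av+du+cuv\equiv0\ (\mathrm{mod}\ q)}}\chi(a+cu)\overline\chi(u)\,\overline\chi(d+cv)\chi(v).$$

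The congruence implies $(a+cu)(d+cv)\equiv\det\gamma$, so the sum vanishes unless $(\det\gamma,q)=1$. Assume this coprimality. If $q\mid a$, then $v$ determines $u$, and the sum is $\sum_v\chi(cv)\overline\chi(d+cv)$. The case $q\mid d$ is symmetric. Hence

$$\mathcal H(\gamma)=r_q(d)\ \text{ if }q\mid a,\qquad \mathcal H(\gamma)=r_q(a)\ \text{ if }q\mid d.\tag{2.1}$$

**Lemma 2.1.** *There is a decomposition $\mathcal H=\mathcal H_0+\mathcal H_1$ with the following properties.*

(i) *We have $\mathcal H_0(\gamma)\preccurlyeq q^{-1}(a,q)(b,q)(c,q)(d,q)$.*

(ii) *Let $k\leqslant C$ be coprime to $q$. Then $\mathcal H_1(\gamma)\mathbf 1_{k\mid\det\gamma}$ is a linear combination of functions*

$$\psi(a/n_1)\,\overline\psi(b/n_2)\,\overline\psi(c/n_3)\,\psi(d/n_4),$$

*where the $n_i$ are positive integers and $\psi$ is nonprincipal, with modulus dividing $qk$. For each $\psi$, the absolute values of the coefficients, weighted by $(n_1n_2n_3n_4)^{-1/2}$, have sum $\preccurlyeq1/k$. In particular, $\mathcal H_1(\gamma)=0$ if $abcd=0$.*

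*Proof.* The sum factors over primes, so first let $q=p$. If $p\nmid abcd$, substitute $x=-(a+cu)/a$ and $y=-(d+cv)/d$. The congruence becomes $1-xy\equiv bc/ad$. Therefore

$$\mathcal H(\gamma)=\frac1{p-1}\sum_{\psi\ (\mathrm{mod}\ p)}g(\chi,\psi)\psi(-ad)\overline\psi(bc),$$

where

$$g(\chi,\psi)=\sum_{x,y\ (\mathrm{mod}\ p)}\chi(x)\overline\chi(x+1)\overline\chi(y)\chi(y+1)\psi(xy-1).$$

By Conrey–Iwaniec [1] and Petrow–Young [22], who use Deligne's theorem, we have $g(\chi,\psi)\ll p$. For principal $\psi$, direct evaluation gives $g(\chi,\psi)=1+\chi(-1)$.

Now suppose $p\mid abcd$ and $p\nmid\det\gamma$. If $p\mid ad$, use equation (2.1). Otherwise the sum is $\chi(-1)r_p(b)$ when $p\mid c$, and $\chi(-1)r_p(c)$ when $p\mid b$.

For a set $I$ of positions in the matrix, let $\mathbf 1_I$ indicate that $p$ divides the entries in those positions. Inclusion–exclusion gives, for every $\gamma$,

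$$\mathcal H(\gamma)=\sum_{\psi\ne\psi_0}\kappa_\psi\,\psi(ad)\overline\psi(bc)+\sum_I\kappa_I\mathbf 1_I(\gamma),\qquad\kappa_\psi\ll1,\quad\kappa_I\ll\min(p,p^{|I|-1}).$$

For general $q$, let $\mathcal H_0$ be the product over $p\mid q$ of the second sums. This proves (i).

For (ii), note that $\kappa_Ip^{-|I|/2}\ll1$. Sorting by $\delta=(ad,k)$ gives

$$\mathbf 1_{k\mid ad-bc}=\sum_{\delta\mid k}\frac1{\varphi(k/\delta)}\sum_{\xi\ (\mathrm{mod}\ k/\delta)}\xi(ad/\delta)\,\overline\xi(bc/\delta).$$

Sorting further by $\delta_1=(a,\delta)$ gives

$$\xi(ad/\delta)=\sum_{\delta_1\delta_2=\delta}\ \sum_{\nu\mid\delta_2}\mu(\nu)\xi(\nu)\,\xi\Big(\frac a{\delta_1\nu}\Big)\xi\Big(\frac d{\delta_2}\Big),$$

and similarly for $bc$. The weighted sum of coefficients is thus $\preccurlyeq(\delta\varphi(k/\delta))^{-1}\preccurlyeq1/k$. □

### 2.2. The spectral family and the Kuznetsov formula

We quote the following from [22, §2]. Let $f$ be a Hecke–Maaß newform or a newform Eisenstein series, of weight zero, level dividing $q$ and central character $\overline\chi^2$. Then $\pi=f\otimes\chi$ has conductor $q^2$ and trivial central character.

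The function $L(s,\pi)$ is entire. Its coefficients $\lambda_\pi(n)=\lambda_f(n)\chi(n)$ are real and satisfy

$$\lambda_\pi(m)\lambda_\pi(n)=\sum_{\delta\mid(m,n),\ (\delta,q)=1}\lambda_\pi(mn/\delta^2).\tag{2.2}$$

The root number $\epsilon_\pi$ is the parity of $f$. We have $L(1/2,\pi)\geqslant0$, by Guo [6] in the cuspidal case. For each real $t$, the family contains an Eisenstein series $\pi_t$ with

$$\lambda_{\pi_t}(\ell)=\chi(\ell)\ell^{-it}+\overline\chi(\ell)\ell^{it}\quad(\ell\text{ prime}),\qquad L(1/2,\pi_t)=|L(1/2+it,\chi)|^2.$$

The family carries a positive measure $\omega$ of polynomial growth. For $1\leqslant|t_\pi|\ll T$, the mass of each cusp form and the density of the $\pi_t$ are $\succcurlyeq q^{-1}$. (Quadratic $\chi$ are excluded in [22] only because this density then vanishes at $t=0$.)

Let $h$ be even, and holomorphic of rapid decay in $|\Im t|\leqslant 2/3$. Write $S(m,n;c)=\sum^*_{y\ (\mathrm{mod}\ c)}\chi^2(y)e((my+n\overline y)/c)$. With a constant absorbed into $\omega$, the opposite sign Kuznetsov formula is

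$$\int\epsilon_\pi h(t_\pi)\lambda_\pi(m)\lambda_\pi(n)\,d\omega=\chi(m)\overline\chi(n)\sum_{c\geqslant1}\frac{S(m,-n;qc)}{qc}B\Big(\frac{4\pi\sqrt{mn}}{qc}\Big).\tag{2.3}$$

Here the usual integral representation of $K_{2it}$ gives

$$B(x)=\int_{\mathbb R}\cos(x\sinh v)\,g(v)\,dv,\qquad g(v)=\int_{\mathbb R}t\tanh(\pi t)h(t)e^{2itv}\,dt.\tag{2.4}$$

Finally, [22, Theorems 1.1 and 1.2] and, for quadratic $\chi$, [1, 28] give

$$\sum_{\substack{\pi\text{ cuspidal}\\|t_\pi|\ll T}}L(1/2,\pi)^3\preccurlyeq CT,\qquad L(1/2,\pi)\preccurlyeq C^{1/3}\quad\text{for all }\pi\text{ with }|t_\pi|\ll T.\tag{2.5}$$

### 2.3. Dirichlet polynomials

We use four standard devices.

**(a)** Apply the approximate functional equation [11, Theorem 5.3], a dyadic partition and Mellin inversion. For $|t_\pi|\ll T$, this bounds $L(1/2,\pi)^2$, up to a negligible error, by $C^\epsilon$ times an average of $|S(\pi)|^2$. Here

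$$S(\pi)=\sum_m\frac{\lambda_\pi(m)}{\sqrt m}W\Big(\frac mM\Big),\qquad W\text{ inert},\quad M\preccurlyeq C,\tag{2.6}$$

and the average does not depend on $\pi$.

The same holds, with error $O(1)$, for $|L(1/2+it,\psi)|^2$ and $|L(1/2+it,\psi)|^4$, where $\psi$ is primitive modulo $Q$ and $|t|\ll T$. The coefficients are then $\psi(m)m^{-it}$ and $\tau(m)\psi(m)m^{-it}$, and the lengths are $\preccurlyeq(QT)^{1/2}$ and $\preccurlyeq QT$.

**(b)** Fix a smooth compactly supported $w$ that equals $1$ near $0$. A contour shift gives

$$L(1/2,\pi)=\sum_m\frac{\lambda_\pi(m)}{\sqrt m}w\Big(\frac m{C^3}\Big)+O_A\big(C^{-3A}(q(1+|t_\pi|))^{2A+1}\big).$$

**(c)** Likewise, for $|t|\ll T$, the function $L(1/2+it,\chi)$ differs negligibly from a trigonometric polynomial with frequencies $O(\log C)$. That polynomial is reproduced by convolution with a Schwartz kernel of width $C^{-\epsilon}$. Hence

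$$|L(1/2+it,\chi)|\preccurlyeq1+\int_{-1}^1|L(1/2+it+iu,\chi)|\,du.\tag{2.7}$$

**(d)** Let $W_1,W_2$ be inert, $H\leqslant h<2H$ and $U\gg1$. Apply Mellin inversion to $W_1(hx/HU)W_2(h(x+1)/HU)$. Up to a negligible error, this function is an integral of functions $h^{iu}W(x/U)$, with $W$ inert, against a measure of mass $\preccurlyeq1$.

### 2.4. The fourth moment at a fixed height

Asymptotic formulæ for the fourth moment that are uniform in the modulus and the height appear in [27]. We need only an upper bound, but we need it up to the square root of the modulus.

**Lemma 2.2.** *Let $Q\geqslant1$, $t\in\mathbb R$ and $T=2+|t|$. Then*

$$\sum_{\psi\ (\mathrm{mod}\ Q)}|L(1/2+it,\psi)|^4\ll_\epsilon(Q+Q^{1/2}T)(QT)^\epsilon.$$

*Proof.* In this proof $C=QT$. It suffices to treat primitive characters. By (a) and orthogonality, we must show that

$$\sum_{m\equiv n\ (\mathrm{mod}\ Q)}\tau(m)\tau(n)\Big(\frac mn\Big)^{it}W\Big(\frac mN\Big)\overline W\Big(\frac nN\Big)\preccurlyeq N\Big(1+\frac T{\sqrt Q}\Big)\tag{2.8}$$

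for inert $W$ and $N\preccurlyeq QT$. The coprimality conditions were dropped by positivity. The diagonal is acceptable.

By symmetry, take $m=n+hQ$ with $H\leqslant h<2H$. Put $U=N/(HQ)\gg1$ and $K=1+|t|/U$. Then $H\preccurlyeq K\ll T$. By (d), it suffices to estimate

$$\sum_{H\leqslant h<2H}h^{iu}\sum_n\tau(n)\tau(n+hQ)\,G\Big(\frac n{hQ}\Big),\qquad G(x)=\Big(1+\frac1x\Big)^{it}W\Big(\frac xU\Big).$$

We use Motohashi's formula [18, Theorem 3]. Let $\lambda_j(n)$, $t_j$ and $\alpha_j$ be the Hecke eigenvalues, spectral parameter and harmonic weight of $u_j$. Then

$$\sum_n\tau(n)\tau(n+l)G(n/l)=\int_0^\infty m(x;l)G(x)\,dx+\sqrt l\sum_j\alpha_j\lambda_j(l)L(1/2,u_j)^2\Theta(t_j)+\mathcal E_c+\mathcal E_h .$$

The terms are as follows.

- The function $m(x;l)$ is a combination of $1$, $\log x$, $\log(1+x)$ and $\log x\log(1+x)$, with coefficients $O(l^{1+\epsilon})$.
- We have $\Theta(r)=\frac14\sum_\pm(1\pm i/\sinh\pi r)\,\Xi(\pm ir)$.
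- The term $\mathcal E_c$ is $\pi^{-1}\sqrt l\int_{\mathbb R}l^{-ir}\sigma_{2ir}(l)|\zeta(1/2+ir)|^4|\zeta(1+2ir)|^{-2}\Theta(r)\,dr$.
- The term $\mathcal E_h$ is the analogue of the sum over $j$ for holomorphic forms of level one and weight $2k$, with $\frac14(-1)^k\Xi(k-1/2)$ in place of $\Theta$.

The transform is $\Xi(z)=2\int G(x)Q_{z-1/2}(1+2x)\,dx$, where $Q_\nu$ is the Legendre function. With $x=\sinh^2(v/2)$, this reads

$$\Xi(z)=2\sqrt\pi\,\frac{\Gamma(z+1/2)}{\Gamma(z+1)}\int_0^\infty G(x)e^{-(z+1/2)v}\,{}_2F_1\Big(\frac12,z+\frac12;z+1;e^{-2v}\Big)dx .$$

Here $v\gg1$ runs over an interval of bounded length, and $e^v\asymp U$. For $\Re z\geqslant0$, the hypergeometric series has coefficients of modulus at most $1$. So it is bounded uniformly in $z$, together with its $v$-derivatives. In particular, $\Xi(k-1/2)\ll U^{1/2}e^{-c_0k}$ for some $c_0>0$.

For $z=ir$, the phase is $2t\log\coth(v/2)-rv$, and its second derivative has size $|t|/U$. The second derivative test gives

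$$\Xi(ir)\preccurlyeq U^{1/2}\big((1+|r|)K\big)^{-1/2}.$$

Integration by parts shows that the range $|r|>KC^\epsilon$ is negligible.

We now sum over $h$. One integration by parts bounds the main terms by $\preccurlyeq HN/K\preccurlyeq N$. By Deligne's bound and the fourth moment of $\zeta$, the terms $\mathcal E_c$ and $\mathcal E_h$ contribute $\preccurlyeq HN^{1/2}\preccurlyeq N(T/Q)^{1/2}$.

For the Maaß forms, we use the standard bounds [19]

$$\sum_{t_j\leqslant Y}\alpha_jL(1/2,u_j)^4\ll Y^{2+\epsilon},\qquad\sum_{t_j\leqslant Y}\alpha_j\lambda_j(n)^2\ll Y^2+n^{1/2+\epsilon},$$

and the spectral large sieve

$$\sum_{t_j\leqslant Y}\alpha_j\Big|\sum_{n\leqslant X}a_n\lambda_j(n)\Big|^2\ll(Y^2+X^{1+\epsilon})\sum_n|a_n|^2.$$

Let $Y\preccurlyeq K$ and $y_h\ll1$. With the Hecke relations, the last two bounds give

$$\sum_{t_j\leqslant Y}\alpha_j\lambda_j(n)^4\preccurlyeq K^2+Q\quad(n\leqslant Q),\qquad\sum_{t_j\leqslant Y}\alpha_j\Big|\sum_{h\leqslant2H}y_h\lambda_j(h)\Big|^4\preccurlyeq K^2H^2 .$$

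Now write $\lambda_j(hQ)=\sum_{\delta\mid(h,Q)}\mu(\delta)\lambda_j(h/\delta)\lambda_j(Q/\delta)$ and apply Hölder's inequality. As in [23], averaging replaces the Ramanujan conjecture. The range $t_j\asymp Y$ contributes

$$\preccurlyeq\frac{N^{1/2}}{(KY)^{1/2}}\cdot Y\,(K^2+Q)^{1/4}(KH)^{1/2}\preccurlyeq N\Big(\frac{(T+\sqrt Q)T}{Q}\Big)^{1/2},$$

since $H\ll N/Q$. This proves equation (2.8). □

## 3. Proof of Theorem 1.1

### 3.1. A twisted cubic moment over many windows

Until Section 3.7, we assume that $C^\eta\ll T\leqslant q^{1/2}$. Let $t_r=r/10$ run over the multiples of $1/10$ in $[T/2,3T]$. The *windows* are the intervals $I_r=[t_r,t_{r+1})$.

Fix an even Schwartz function $\phi\geqslant0$ with $\phi\geqslant1$ on $[-2,2]$, such that $\int\phi(t)e^{itv}dt$ is supported in $|v|\leqslant1$. Put

$$h_r(t)=\coth(\pi t)\big(\phi(t-t_r)-\phi(t+t_r)\big).$$

This is admissible in equation (2.3). On the whole spectrum, including exceptional parameters, it is real and satisfies

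$$h_r(t)\geqslant\mathbf 1_{I_r}(t)-O_A\big((T+|t|)^{-A}\big).\tag{3.1}$$

**Proposition 3.1.** *Let $S(\pi)$ be as in equation (2.6), and let $n\leqslant T$ be coprime to $q$. For any complex numbers $\mathbf z=(z_r)$, we have*

$$\sum_rz_r\int h_r(t_\pi)\lambda_\pi(n)L(1/2,\pi)|S(\pi)|^2\,d\omega\preccurlyeq\frac T{\sqrt n}\|\mathbf z\|_1+\sqrt n\,T\|\mathbf z\|_2 .$$

The point is that the second term involves only the $\ell^2$-norm. The proof ends in Section 3.5.

Put $h=\sum_rz_rh_r$. Since $L(1/2,\pi)=\epsilon_\pi L(1/2,\pi)$, we may insert $\epsilon_\pi$. We then expand $L(1/2,\pi)$ by (b) and split it dyadically. By equation (2.2),

$$\lambda_\pi(n)\overline{S(\pi)}=\sum_{kk'=n}\sqrt{\frac k{k'}}\ \sum_{k\mid D}\frac{\lambda_\pi(D)}{\sqrt D}\,\overline W\Big(\frac{Dk'}{kM}\Big).$$

It therefore suffices to prove

$$\mathcal N\preccurlyeq k^{-1}T\|\mathbf z\|_1+T\|\mathbf z\|_2,\tag{3.2}$$

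where

$$\mathcal N=\sum_{m_1,m_2}\sum_{k\mid D}\frac{W_1(m_1/M_1)W_2(m_2/M_2)W_3(D/M_3)}{\sqrt{m_1m_2D}}\int\epsilon_\pi h(t_\pi)\lambda_\pi(m_1)\lambda_\pi(m_2)\lambda_\pi(D)\,d\omega.$$

Here the $W_i$ are inert, $M_1,M_2\ll C^3$, and $M_3\preccurlyeq Cn\leqslant q^2$.

### 3.2. Application of the Kuznetsov formula

The spectral integral in $\mathcal N$ equals

$$\chi(m_1)\overline\chi(m_2)\sum_{c\geqslant1}\frac1{qc}B\Big(\frac{4\pi\sqrt{m_1m_2D}}{qc}\Big)\sum_{\substack{\alpha,\beta\ (\mathrm{mod}\ qc)\\\alpha\beta\equiv D}}\chi(\alpha)\overline\chi(\beta)\,e\Big(\frac{m_1\alpha-m_2\beta}{qc}\Big).\tag{3.3}$$

Indeed, both expressions vanish unless $(m_1m_2D,q)=1$. In that case, sorting by $\delta=(\beta,c)$ shows that the inner sum is

$$\sum_{\delta\mid(m_1,D,c)}\delta\,\chi(D)\overline\chi^2(\delta)\,S(m_1D/\delta^2,-m_2;qc/\delta).$$

The claim now follows from equations (2.2) and (2.3).

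For our choice of $h$, the function $g$ in equation (2.4) is

$$g(v)=2\sum_rz_r\int_{\mathbb R}t\,\phi(t-t_r)\cos(2tv)\,dt.$$

It is supported in $|v|\leqslant1/2$ and has integral zero. It satisfies $\|g\|_\infty\ll T\|\mathbf z\|_1$ and, by Plancherel, $\|g\|_2\ll T\|\mathbf z\|_2$.

The phases in $B(x)$ are $\pm2t_rv\pm x\sinh v$. Integration by parts shows that $B$ and $B''$ are negligible for $x\geqslant0$ outside $[T/2,7T]$. Since $B$ is even and $B(0)=0$, we get $B(x)\ll C^{-A}x^2\|\mathbf z\|_1$ there. The trivial bound for Kloosterman sums then lets us replace $B$ by $B_0(x)=B(x)\rho(x/T)$. Here $\rho\in C_c^\infty(0,\infty)$ is fixed and equals $1$ on $[1/2,7]$.

The function $B$ is the Fourier transform of $g(v)/\cosh v$ in the bounded variable $\sinh v$. Consequently,

$$\|B_0^{(j)}\|_{L^2(dx)}\ll_jT\|\mathbf z\|_2,\qquad\int B_0(x)W(x)\,dx\preccurlyeq T\|\mathbf z\|_1,\tag{3.4}$$

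for any smooth $W$ with $x^jW^{(j)}(x)\ll_jC^{j\epsilon}$. The second bound holds because the Fourier transform of $\rho(x/T)W(x)$ has $L^1$-norm $\preccurlyeq1$.

### 3.3. Poisson summation

Expand $\chi(m_1)$ and $\overline\chi(m_2)$ in additive characters. The two Gauß sums produce the factor $1/q$. Apply Poisson summation in $m_1$ and $m_2$, with dual variables $a$ and $d$, so that $\alpha\equiv a+cu$ and $\beta\equiv d+cv$.

The condition $\alpha\beta\equiv D\pmod{qc}$ says that $D=ad-bc$ for an integer $b$, and that $b+av+du+cuv\equiv0\pmod q$. Thus, up to a negligible error,

$$\mathcal N=\frac1q\sum_{\substack{\gamma\in\mathrm M_2(\mathbb Z)\\c>0,\ k\mid\det\gamma}}\mathcal H(\gamma)\Phi(\gamma).\tag{3.5}$$

Here, with $D=\det\gamma$ and $x=4\pi\sqrt{y_1y_2D}$,

$$\Phi(\gamma)=\frac1{\sqrt D}\int_0^\infty\!\!\int_0^\infty F(y_1,y_2,c,D)\,e(ay_1-dy_2)\frac{dy_1\,dy_2}{\sqrt{y_1y_2}},\tag{3.6}$$

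$$F=W_1\Big(\frac{qcy_1}{M_1}\Big)W_2\Big(\frac{qcy_2}{M_2}\Big)W_3\Big(\frac D{M_3}\Big)B_0(x).$$

Extended by zero, $\Phi$ is a Schwartz function on $\mathbb R^4$. It is supported where $D\asymp M_3$ and $c\asymp\sqrt{M_1M_2M_3}/C$.

Integration by parts in $y_1$ and $y_2$ restricts us to $|a|y_1,|d|y_2\preccurlyeq T$. As $y_1y_2\asymp T^2/M_3$, we may assume in trivial estimates that $|ad|,|bc|\preccurlyeq M_3$.

### 3.4. Degenerate terms

**The terms with $ad=0$.** Let $a=0$, and fix $D=-bc$ and $c\mid D$. As a function of $d$, $\Phi$ is the Fourier transform of a function $f(y_2)$. Changing the variable $y_1$ to $x$ and using equation (3.4), we find

$$f(y_2)\preccurlyeq\frac{T\|\mathbf z\|_1}{y_2D}\Big|W_2\Big(\frac{qcy_2}{M_2}\Big)\Big|.$$

By equation (2.1) and Poisson summation, the sum over $d$ is either zero or

$$\frac1q\sum_dr_q(d)\widehat f(d)=\frac1q\sum_{(m,q)=1}f(m/q)\preccurlyeq\frac{T\|\mathbf z\|_1}D .$$

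Summing over $c\mid D$ and over $D\asymp M_3$ with $k\mid D$ gives $\preccurlyeq k^{-1}T\|\mathbf z\|_1$. The case $d=0$ is symmetric.

For the remaining estimates, put $y_1=ye^w$ and $y_2=ye^{-w}$, where $y=x/(4\pi\sqrt D)$. Then

$$\Phi(\gamma)=\frac{W_3(D/M_3)}{2\pi D}\int B_0(x)\int W_1W_2\,e(\vartheta(w))\,dw\,dx,\qquad\vartheta(w)=y(ae^w-de^{-w}).\tag{3.7}$$

The terms $a=d=0$ were counted twice above. For them, $|\mathcal H|\leqslant q$, and equations (3.4) and (3.7) give $\Phi\preccurlyeq T\|\mathbf z\|_1/D$. They too contribute $\preccurlyeq k^{-1}T\|\mathbf z\|_1$.

**The terms with $b=0$.** In equation (3.7), we have $\vartheta''=\vartheta$ and $\vartheta'^2-\vartheta''^2=4ady^2$. If $b=0$, then $ady^2=Dy^2\asymp T^2$. So $|\vartheta'|\gg T$, and $|\vartheta'|$ dominates all higher derivatives. Repeated integration by parts shows that these terms are negligible.

**The contribution of $\mathcal H_0$ when $abcd\neq0$.** By the same identity, either $|\vartheta'|$ or $|\vartheta''|$ is at least $2y\sqrt{|ad|}$ throughout, according to the sign of $ad$. The derivative tests bound the $w$-integral by $\preccurlyeq(|ad|T^2/M_3)^{-1/4}$. Since $\int|B_0|\ll T^{3/2}\|\mathbf z\|_2$, we obtain

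$$\Phi(\gamma)\preccurlyeq T\|\mathbf z\|_2M_3^{-3/4}|ad|^{-1/4}.$$

By Lemma 2.1(i), the contribution to equation (3.5) is

$$\preccurlyeq\frac{T\|\mathbf z\|_2}{q^2M_3^{3/4}}\sum_{0<|ad|\preccurlyeq M_3}\frac{(a,q)(d,q)}{|ad|^{1/4}}\sum_{0<|bc|\preccurlyeq M_3}(b,q)(c,q)\preccurlyeq\frac{M_3}{q^2}T\|\mathbf z\|_2\preccurlyeq T\|\mathbf z\|_2 .$$

### 3.5. The fourth moment side

It remains to treat $\mathcal H_1$. Fix the signs of $a,b,d$. Let $\widetilde\Phi(\mathbf u)$ be the Mellin transform of $\Phi$ on this orthant, evaluated at $1/2+iu_1,\dots,1/2+iu_4$ in the variables $|a|,|b|,c,|d|$.

Apply Lemma 2.1(ii) and Mellin inversion. The characters are nonprincipal, so no poles are crossed on the way to the critical line. The contribution is

$$\preccurlyeq\frac1{qk}\int_{\mathbb R^4}|\widetilde\Phi(\mathbf u)|\sum_{i=1}^4\sum_{Q\mid qk}\ \sum_{\psi\ (\mathrm{mod}\ Q)}|L(1/2+iu_i,\psi)|^4\,d\mathbf u.\tag{3.8}$$

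We control $\widetilde\Phi$ in $L^2$. Change the variable $b$ to $D$ and apply Plancherel in $a$ and $d$. This shows that the map $F\mapsto\Phi$ in equation (3.6) is an isometry:

$$\int_{\mathbb R^4}|\Phi|^2=\int|F|^2\,\frac{dy_1\,dy_2\,dc\,dD}{y_1y_2cD}\ll\int|B_0(x)|^2\frac{dx}x\ll T\|\mathbf z\|_2^2.\tag{3.9}$$

For the middle step, use $cy_1$, $cy_2$, $D$ and $x$ as coordinates.

Write $E_a=a\,\partial/\partial a$, and similarly for the other variables. Under the isometry, the following operators correspond.

| On $\Phi$ | On $F$ |
|---|---|
| $E_a-E_d$ | $E_{y_2}-E_{y_1}$ |
| $E_c-E_b$ | $E_c$ |
| $E_a+E_b+1$ | $E_D-E_{y_1}$ |
| $E_b$ | $\big(1-4x^{-2}(E_{y_1}-\frac12)(E_{y_2}-\frac12)\big)(E_D-\frac12)$ |

The first three rows follow by rescaling in equation (3.6). The last follows from $E_b=(D-ad)\,\partial/\partial D$ and integration by parts.

The first three operators on $F$ annihilate $x$. They therefore act only on the inert weights, and each costs a factor $C^\epsilon$. By equation (3.4), each application of the fourth costs $\preccurlyeq T$ in $L^2$. Put

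$$\Omega=(1+|u_2|/T)(1+|u_1-u_4|)(1+|u_2-u_3|)(1+|u_1+u_2|).$$

Plancherel's theorem for the Mellin transform gives $\int|\widetilde\Phi|^2\Omega^6\,d\mathbf u\preccurlyeq T\|\mathbf z\|_2^2$.

We have $|u_i|\ll T\Omega$ and $T\leqslant q^{1/2}$. So Lemma 2.2 bounds the triple sum in equation (3.8) by $\preccurlyeq qk\,\Omega^2$. By Cauchy–Schwarz, equation (3.8) is

$$\preccurlyeq\Big(\int|\widetilde\Phi|^2\Omega^6\,d\mathbf u\Big)^{1/2}\Big(\int\Omega^{-2}\,d\mathbf u\Big)^{1/2}\preccurlyeq T\|\mathbf z\|_2 .$$

This proves equation (3.2), and hence Proposition 3.1. □

### 3.6. Amplification

Let $\Lambda\geqslant 1$ satisfy $4\Lambda^2\leqslant T$. Let $\mathcal P$ be the set of primes $\ell\nmid q$ in $[\Lambda,2\Lambda]$, and put $P=\#\mathcal P$. For a matrix $X$ indexed by $\mathcal P$, let $\|X\|$ be its Hilbert–Schmidt norm, and write

$$X[\pi]=\sum_{\ell,\ell'\in\mathcal P}X(\ell,\ell')\lambda_\pi(\ell)\lambda_\pi(\ell').$$

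**Lemma 3.2.** *For any positive semidefinite Hermitian matrices $X_r$, we have*

$$\sum_r\int_{t_\pi\in I_r}L(1/2,\pi)^3X_r[\pi]\,d\omega\preccurlyeq T\sum_r\operatorname{tr}X_r+T\Lambda^2\Big(\sum_r\|X_r\|^2\Big)^{1/2}.$$

*Proof.* Use (a) to replace two factors $L(1/2,\pi)$ by $|S(\pi)|^2$. The integrand is nonnegative on the whole spectrum. By equation (3.1), we may therefore replace $\mathbf 1_{I_r}$ by $h_r$. Next,

$$X_r[\pi]=\operatorname{tr}X_r+\sum_{\ell,\ell'}X_r(\ell,\ell')\lambda_\pi(\ell\ell').$$

Proposition 3.1, with $n=1$ and $n=\ell\ell'$, gives the bound

$$T\sum_r\operatorname{tr}X_r+\frac T\Lambda\sum_r\sum_{\ell,\ell'}|X_r(\ell,\ell')|+T\Lambda\sum_{\ell,\ell'}\Big(\sum_r|X_r(\ell,\ell')|^2\Big)^{1/2}.$$

Positivity gives $\sum_{\ell,\ell'}|X_r(\ell,\ell')|\leqslant P\operatorname{tr}X_r$. Cauchy–Schwarz in the last term completes the proof. □

### 3.7. Completion of the proof

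Put $\Delta=C/V^6$. By equation (2.5), we have $\Delta\succcurlyeq1$ whenever $N(T,V)>0$. If $T\geqslant q^{1/2}$, Corollary A.2 gives $N(T,V)\preccurlyeq\Delta^2\preccurlyeq\Delta^4$.

Now let $T\leqslant q^{1/2}$, and set $m_r=\int_{I_r}|L(1/2+it,\chi)|^6dt$. We claim that any set $\mathcal R$ of $R$ windows satisfies

$$\sum_{r\in\mathcal R}m_r\preccurlyeq C^{1+\eta}R^{3/4}.\tag{3.10}$$

By equation (2.5), each $m_r$ is $\preccurlyeq C$. So we may assume $R\geqslant C^\eta$, which forces $T\gg C^\eta$. Take $\Lambda=R^{1/4}$. Then $4\Lambda^2\leqslant T$ and $P\gg\Lambda/\log C$.

Let $A(t)=\sum_{\ell\in\mathcal P}\overline\chi^2(\ell)\ell^{2it}$, and call $r$ *exceptional* if $|A(t_r)|>P/2$. Choose $j\ll_\eta1$ with $\Lambda^j\geqslant T$. The discrete mean value theorem, applied to $A^j$, gives $\sum_r|A(t_r)|^{2j}\preccurlyeq\Lambda^{2j}$. So there are $\preccurlyeq1$ exceptional windows, and they contribute $\preccurlyeq C$.

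For the other $r\in\mathcal R$, put $x_r(\ell)=\overline\chi(\ell)\ell^{it_r}$ and $X_r(\ell,\ell')=x_r(\ell)\overline{x_r(\ell')}$. For $t\in I_r$, we have $|(\ell/\Lambda)^{i(t-t_r)}-1|\leqslant1/10$. Hence

$$X_r[\pi_t]^{1/2}=\Big|\sum_{\ell\in\mathcal P}\ell^{i(t_r-t)}+\sum_{\ell\in\mathcal P}\overline\chi^2(\ell)\ell^{i(t_r+t)}\Big|\geqslant\frac{9P}{10}-\frac{6P}{10}.$$

Put $X_r=0$ for all remaining $r$. Keeping only the $\pi_t$ in Lemma 3.2, we get

$$\frac{\Lambda^2}q\sum_{\substack{r\in\mathcal R\\r\text{ not exceptional}}}m_r\preccurlyeq TR\Lambda+T\Lambda^3\sqrt R .$$

This proves equation (3.10).

If $T\leqslant C^\eta$, then $N(T,V)\ll C^\eta$ trivially. Otherwise, apply equation (3.10) to the windows within distance $1$ of the $N=N(T,V)$ points. By equation (2.7), we obtain $NV^6\preccurlyeq C^{1+\eta}N^{3/4}$. As $\eta$ is arbitrary, equation (1.1) follows.

The set of $t\in[T,2T]$ with $|L(1/2+it,\chi)|\geqslant V$ has measure at most $2N(T,V)$. Summing dyadically over $V$ and the height gives equation (1.2). Negative $t$ are covered by passing to $\overline\chi$, and $|t|\leqslant2$ by equation (2.5). □

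## 4. Implications

### 4.1. Proofs of Corollaries 1.2 and 1.3

Corollary 1.2 follows from equation (1.1) with $V=(qT)^{1/6-\delta}$, summed over dyadic heights.

For Corollary 1.3, it suffices to show that $N(T,V)\preccurlyeq C^{1/17}\Delta^2$. For $T\geqslant q^{1/2}$, this follows from Corollary A.2.

Let $T\leqslant q^{1/2}$. Lemma A.1, with $J=1$ and $G=T_0=T$, and equation (2.7) give

$$N(T,V)\preccurlyeq q^{1/2}V^{-2}=(q/T^2)^{1/6}\Delta^{1/3}.$$

We also have $N(T,V)\ll T$ and $N(T,V)\preccurlyeq\Delta^4$. A weighted geometric mean of the three bounds yields

$$N(T,V)\preccurlyeq T^{3/17}\,(\Delta^4)^{8/17}\big((q/T^2)^{1/6}\Delta^{1/3}\big)^{6/17}=C^{1/17}\Delta^2.\qquad\square$$

### 4.2. Proof of Theorem 1.4

By equation (2.5), the forms with $|t_f|\ll q^{2\eta}$ contribute $\ll q^{4+O(\eta)}$. So we may restrict to $t_\pi\in[T,2T]$ with $C^\eta\leqslant T\leqslant q^{1/2}$.

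Let $\mathcal S$ be the set of non-dihedral cusp forms in this range with $L(1/2,\pi)\geqslant V$, and now put $\Delta=C/V^3$. It suffices to show that $\#\mathcal S\ll C^{\eta}\Delta^4$. Equation (2.5) gives $\#\mathcal S\preccurlyeq T\Delta$, so we may assume $C^{-\epsilon}\leqslant\Delta\leqslant T^{1/3}$. Take $\Lambda=C^{\eta/10}\Delta$. Then $4\Lambda^2\leqslant T$ and $P\gg\Lambda/\log C$.

We first discard the forms with $\sum_{\ell\in\mathcal P}\lambda_\pi(\ell)^2<P/2$, by the method of Linnik and Duke–Kowalski [4]. For such a form, the numbers $a_\ell=\lambda_\pi(\ell^2)=\lambda_\pi(\ell)^2-1$ satisfy

$$\Big|\sum_\ell a_\ell\Big|>\frac P2,\qquad\sum_\ell|a_\ell|\ll P,\qquad a_\ell\ll\Lambda^{1/2}.$$

Fix $j$, and let $n$ run over products of $j$ distinct primes of $\mathcal P$. Expanding $(\sum a_\ell)^j$ shows that $|\sum_n\lambda_{\mathrm{Sym}^2\pi}(n)|\gg_jP^j$.

The lifts $\Pi=\mathrm{Sym}^2\pi$ are cuspidal on $\mathrm{GL}_3$, unramified outside $q$, and of analytic conductor $C^{O(1)}$. Each arises from at most $\tau(q)$ forms, since it determines $\pi$ up to a quadratic twist [24]. The large sieve of Thorner–Zaman [25, Theorem 1.1] gives

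$$\sum_\Pi\Big|\sum_{n\leqslant X,\ (n,q)=1}b_n\lambda_\Pi(n)\Big|^2\ll(CX)^\epsilon\big(X+C^{O(1)}\big)\sum_n|b_n|^2 .$$

Take $X=(2\Lambda)^j$ with $j$ large in terms of $\eta$. It follows that only $\preccurlyeq1$ forms are discarded.

For each remaining $\pi\in\mathcal S$, let $x_\pi$ be the unit vector in the direction of $(\lambda_\pi(\ell))_{\ell\in\mathcal P}$. Put

$$X_r=\sum_{\pi\in\mathcal S,\ t_\pi\in I_r}x_\pi x_\pi^{\mathsf T},\qquad Y=\sum_r\|X_r\|^2=\sum_r\sum_{\substack{\pi,\pi'\in\mathcal S\\t_\pi,t_{\pi'}\in I_r}}\langle x_\pi,x_{\pi'}\rangle^2.$$

Then $\sum_r\operatorname{tr}X_r=\#\mathcal S\leqslant Y$. The forms in $\mathcal S$ contribute $\succcurlyeq q^{-1}V^3\Lambda Y=C^{\eta/10}TY$ to the left side of Lemma 3.2. Hence

$$C^{\eta/10}Y\preccurlyeq Y+\Lambda^2Y^{1/2}.$$

So $\#\mathcal S\leqslant Y\ll\Lambda^4\leqslant C^\eta\Delta^4$, as required. Forms of level one are not dihedral, which gives the last assertion. □

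## A. Large heights

This appendix adapts Heath-Brown's method [7] to a fixed character.

**Lemma A.1.** *Let $1\leqslant G\leqslant\min(T,T_0)$. Let $u_1,\dots,u_J\in[T,2T]$ be $G$-spaced points in an interval of length $T_0$. Then*

$$\sum_{j\leqslant J}\int_{|t-u_j|\leqslant2G}|L(1/2+it,\chi)|^2dt\preccurlyeq JG+(JC/G)^{1/2}+J(GT_0)^{1/4}.$$

*Proof.* Use (a), with length $N\preccurlyeq C^{1/2}$. Majorise the $j$th interval by $\phi((t-u_j)/G)$ and open the square. The diagonal contributes $\preccurlyeq JG$.

Consider the pairs $(n+h,n)$ with $H\leqslant h<2H$. They contribute only if $Y=N/H\gg G$. Apply (d), and then Poisson summation in $n$. It suffices to bound

$$\frac G{qY}\sum_{H\leqslant h<2H}\sum_{m\in\mathbb Z}|\mathcal K(h,m)|\,\Big|\widehat F\Big(\frac{hm}q\Big)\Big|,\qquad F(y)=W\Big(\frac yY\Big)\sum_j\Big(1+\frac1y\Big)^{-iu_j}.$$

Here $W$ is inert, and $\mathcal K(h,m)=\sum_{x\ (\mathrm{mod}\ q)}\chi(x+h)\overline\chi(x)e(mx/q)$.

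We have $\mathcal K(h,0)=r_q(h)$ and $\widehat F(0)\preccurlyeq JY^2/T$. So $m=0$ contributes $\preccurlyeq JGN/C\preccurlyeq JG$.

For $m\ne0$, Weil's bound gives $\mathcal K(h,m)\preccurlyeq q^{1/2}(hm,q)^{1/2}$. Integration by parts restricts us to $|hm|\preccurlyeq n_0=q(T+Y)/Y^2$. Apply Cauchy–Schwarz in the single variable $hm$, and then Poisson summation. These terms contribute

$$\preccurlyeq\frac GY\Big(n_0\sum_{l\in\mathbb Z}\Big|\int F(y)\overline{F(y+lq)}\,dy\Big|\Big)^{1/2}.\tag{A.1}$$

For $l=0$, only pairs with $|u_j-u_{j'}|\preccurlyeq Y$ matter. Thus $\int|F|^2\preccurlyeq JY\min(Y,T)/G$, which contributes $\preccurlyeq(JC/G)^{1/2}$ to equation (A.1).

If $Y>T$, then $Y\preccurlyeq q$, because $Y^2\preccurlyeq C$. There are then $\preccurlyeq1$ values of $l$, each bounded by the term $l=0$. So assume $Y\leqslant T$, in which case $n_0\asymp C/Y^2$.

Let $w=lq\ne0$. The phase of the pair $(j,j')$ has derivative

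$$\frac{u_j}{(y+w)(y+w+1)}\Big(\varrho(y)-\frac{u_{j'}}{u_j}\Big),\qquad\varrho(y)=\Big(1+\frac wy\Big)\Big(1+\frac w{y+1}\Big).$$

On the support, $\varrho$ is monotone, $|\varrho-1|\asymp|w|/Y$ and $|\varrho'|\asymp|w|/Y^2$. Remove an interval of length $Y(n_0|l|)^{-1/2}$ around the point where the bracket is smallest, and integrate by parts elsewhere. This bounds the integral by $\preccurlyeq Y(n_0|l|)^{-1/2}$.

If $|l|$ exceeds a large multiple of $YT_0/C$, the bracket is $\gg|w|/Y$ throughout. The bound then improves to $\preccurlyeq Y(n_0|l|)^{-1}$. Hence the terms $l\ne0$ contribute

$$\preccurlyeq\frac GY\,J\big((YT_0)^{1/2}+Y\big)^{1/2}\ll J(GT_0)^{1/4}$$

to equation (A.1). □

**Corollary A.2.** *If $T\geqslant q^{1/2}$, then $N(T,V)\preccurlyeq\Delta^2$, where $\Delta=C/V^6$.*

*Proof.* Assume $N(T,V)>0$, and put $G=V^2C^{-\eta}$ and $T_0=G^3$. By equation (2.5), we have $G\leqslant C^{1/3}\leqslant T$. If $G<1$, then trivially $N(T,V)\ll C^{6\eta}\Delta^2$.

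Otherwise, suppose that $R$ of the points lie in an interval of length $T_0$. Apply Lemma A.1 to a maximal $G$-spaced subset of them. By equation (2.7),

$$RV^2\preccurlyeq RG+(RC/G)^{1/2},$$

so $R\preccurlyeq C^\eta\Delta$. The range $[T,2T]$ is covered by $1+T/T_0\preccurlyeq C^{3\eta}\Delta$ such intervals. Since $\eta$ is arbitrary, the result follows. □
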